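\documentclass{amsart}

\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\h}{\mathfrak h}
\newcommand{\bb}{\mathfrak b}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pp}{\mathbf p}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Kac--Moody groups and cusp singularities]{The conjugation quotient map for Kac--Moody groups, cusp singularities and deformed Poisson W--algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Brieskorn's theorem on simple singularities to cusp singularities, as envisaged by Slodowy in the 1980s. For every cusp singularity which is a complete intersection we exhibit a subregular element of a Kac--Moody group of indefinite type, and a transversal slice to its conjugacy class, such that the restriction of the fundamental characters to the slice is a semiuniversal deformation of the singularity. The same calculation determines the subregular deformed Poisson W--algebras of types $D$ and $E$. They are given by the Jacobian bracket of a polynomial $xyz-P(x)-Q(y)-R(z)$.
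\end{abstract}

\maketitle

\section*{Introduction}

At the Nice congress in 1970 Brieskorn announced a proof of a conjecture of Grothendieck: a simple singularity of type $A$, $D$ or $E$, together with its semiuniversal deformation, can be found in the simple algebraic group $G$ of the same type (see \cite{Br}, and \cite{SL} for a full account). If $G$ is simply connected of rank $n$, its fundamental characters form the conjugation quotient map $\chi:G\to T/W\simeq\C^n$. The class of a subregular unipotent element has codimension $n+2$, and the deformation is the restriction of $\chi$ to a slice transversal to that class.

After the simple singularities come the simple elliptic singularities and the cusps. The hypersurface cusps are
\begin{equation}\label{Tpqr}
xyz=x^p+y^q+z^r,\qquad \frac1p+\frac1q+\frac1r<1.
\end{equation}
For cusps of small multiplicity Looijenga \cite{Lo1,Lo2} described the base of the semiuniversal deformation by a partial compactification of a quotient $T/W$, where $W$ is now an infinite Weyl group. For (\ref{Tpqr}) its Dynkin diagram is the tree $T_{p,q,r}$. Slodowy \cite{SlH,SlA,SlC} recognized Looijenga's spaces as the targets of conjugation quotient maps for Kac--Moody groups, and the fundamental characters as their coordinates. His aim was an extension of Brieskorn's theorem, in which the total space of the deformation would be found inside the Kac--Moody group.

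For simple elliptic singularities this was achieved by Helmke and Slodowy \cite{HS}; see also \cite{GS,Da}. These works rely on the relation between conjugacy classes in loop groups and principal bundles on elliptic curves. The groups attached to cusps are of indefinite type, and no such description is available for them. The closest result that we know is due to Mokler \cite{Mo}, following Br\"uchert's work \cite{Bru} on the affine case. He showed that the fundamental characters converge near the base point of the Steinberg cross--section and define a regular analytic map there. This concerns regular elements and produces no singularity. To our knowledge the cusp case of Slodowy's problem has remained open.

In this paper we solve it for all cusp singularities which are complete intersections. A surface which is a fiber of a map $\C^{n+2}\to\C^n$ is a complete intersection, so no other cusp can arise in this way. For each of these cusps we construct an element $g_0$ of a Kac--Moody group of rank $n$ whose conjugacy class has codimension $n+2$, and a slice $S$ transversal to this class. Here tangent spaces to classes are taken in the Hilbert completion of the Lie algebra. Theorem \ref{main} states that the fundamental characters converge on $S$ near $g_0$ and that
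$$
\chi:(S,g_0)\to(\C^n,0)
$$
is a semiuniversal deformation of the cusp. For instance, the group $E_{10}$ contains the semiuniversal deformation of the singularity $xyz=x^3+y^2+z^7$.

Our slices are Kac--Moody versions of the slices which Sevostyanov attached to elements $s$ of finite Weyl groups, generalizing Steinberg's cross--section \cite{St}. In \cite{Se} he equipped them with Poisson structures and called the resulting algebras of functions deformed Poisson W--algebras $W_s(G)$. For subregular slices he calculated the bracket when $G=SL_3$. In Theorem \ref{poisson} we calculate it for all groups of types $D$ and $E$. The whole slice is the family of surfaces
$$
xyz=P(x)+Q(y)+R(z)+\mathrm{const},
$$
where $P,Q,R$ run over the monic polynomials without constant term whose degrees are the lengths of the three arms of the Dynkin diagram. The bracket is a constant multiple of the Jacobian bracket.

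The construction is easiest to describe for the diagram $T_{p,q,r}$. Let $s_0$ be the reflection at the branch vertex, and let $c_1,c_2,c_3$ be Coxeter elements of the three chains left after removing it. The slice is attached to the element $s_0c_1s_0c_2s_0c_3$ of length $n+2$. The characters belonging to the chains serve to eliminate $n-1$ of the coordinates. The last character becomes an equation in the three coordinates which belong to the three occurrences of $s_0$. We use a variant of this element for trees with two adjacent central vertices, which also covers the cusps of embedding dimension four. The characters are infinite series, but in a suitable grading only their first two or three terms matter, and these come from extremal weights (Proposition \ref{lead}). In this grading the cusp degenerates to a cycle of coordinate planes. Such degenerations are familiar from the work of Gross, Hacking and Keel \cite{GHK}.

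\section{Cusp singularities and their deformations}\label{cusps}

In this section we recall the equations of the complete intersection cusps and the criterion for semiuniversality.

Let $\pp=(p_1,p_2,p_3,p_4)$ be a quadruple of positive integers, indexed by $k\in\Z/4$, and put $n=p_1+p_2+p_3+p_4-2$. We consider the following cases:
\begin{enumerate}
\item[(a)] all $p_k\geq2$, and some $p_k>2$;
\item[(b)] $\pp=(p,q-1,r,1)$, where $\frac1p+\frac1q+\frac1r<1$;
\item[(c)] $\pp=(p,q-1,r,1)$, where $q=2$ and $(p,r)$ is $(2,n-2)$ with $n\geq4$, $(3,3)$, $(3,4)$ or $(3,5)$.
\end{enumerate}
We refer to (a) and (b) as the \emph{cusp case} and to (c) as the \emph{finite case}. Let $X_\pp$ be the germ at $0\in\C^4$ of the surface $E_1=E_2=0$, where
\begin{equation}\label{X}
E_k=E_{k+2}=x_{k-1}x_{k+1}-x_k^{p_k}-x_{k+2}^{p_{k+2}}.
\end{equation}
In case (b) one can eliminate $x_4$, and $X_\pp$ becomes the hypersurface (\ref{Tpqr}).

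\begin{proposition}{\bf (\cite{Ka})}\label{karras}
In cases (a) and (b) the germ $X_\pp$ is a cusp singularity. Every cusp singularity which is a complete intersection is isomorphic to one of these germs.
\end{proposition}

Let $X$ be an isolated surface singularity defined in $\C^4$ by two equations $E_1,E_2$. Write $\epsilon_1=\epsilon_3$, $\epsilon_2=\epsilon_4$ for the basis of $\mathcal O_X^2$ and put $E=E_1\epsilon_1+E_2\epsilon_2$. The quotient of $\mathcal O_X^2$ by the submodule generated by the $\partial E/\partial x_k$ is denoted by $T^1_X$. If $E$ depends on parameters $t_i$, the Kodaira--Spencer map of this deformation sends $\partial/\partial t_i$ to the class of $\partial E/\partial t_i|_{t=0}$ in $T_X^1$.

\begin{proposition}{\bf (\cite{Lo3}, Chapter 6)}\label{KS}
A deformation of an isolated complete intersection singularity over a smooth base is semiuniversal if and only if its Kodaira--Spencer map is bijective.
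\end{proposition}

This condition depends only on the formal completion of the deformation. Moreover, formally isomorphic analytic germs are analytically isomorphic \cite{Ar}. We may therefore use formal changes of coordinates.

\begin{lemma}\label{tjur}
In the cusp case $\dim T^1_{X_\pp}\geq n$.
\end{lemma}

\begin{proof}
In case (b) it is classical that the Tjurina number of (\ref{Tpqr}) is $p+q+r-2=n$. In case (a) we have $\partial E/\partial x_k=x_{k+2}\epsilon_{k+1}-p_kx_k^{p_k-1}\epsilon_k$. Denote by $[y]$ the coefficient of a monomial vector $y$. The $n$ linear forms
$$
[x_k^j\epsilon_k]\quad(0\leq j\leq p_k-2),\qquad [x_k^{p_k-1}\epsilon_k]+p_k[x_{k+2}\epsilon_{k+1}]
$$
on $\C[[x]]^2$ are independent. They vanish on all multiples of these derivatives and of the equations (\ref{X}).
\end{proof}

Define a symmetric $4\times4$ matrix $M$ by $(M\delta)_k=p_k\delta_k-\delta_{k-1}-\delta_{k+1}$. Put $\eta=1$ in the cusp case and $\eta=-1$ in the finite case.

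\begin{lemma}\label{weights}
The matrix $M$ is invertible, and the solution $v$ of the equation $Mv=\eta\cdot(1,1,1,1)$ has positive entries.
\end{lemma}

\begin{proof}
In case (a) $M$ is positive definite. In cases (b) and (c) the Schur complement of its last diagonal entry is $\mathrm{diag}(p,q,r)-J$, where all entries of $J$ equal $1$. This matrix has determinant $pqr(1-\frac1p-\frac1q-\frac1r)\neq0$, and it is positive definite in case (b). The inverse of a positive definite matrix with nonpositive off--diagonal entries has nonnegative entries, which settles the cusp case. In case (c) we have
$v=(\frac\sigma p,\frac{\sigma+1}2,\frac\sigma r,\frac{\sigma+1}2)$, where $\sigma=3(\frac2p+\frac2r-1)^{-1}>0$.
\end{proof}

\section{Transversal slices to conjugacy classes in Kac--Moody groups}\label{slices}

In this section we define the slice, prove that the fundamental characters converge on it, and show that it is transversal to a class of codimension $n+2$.

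Let $\Gamma_\pp$ be the tree with vertices $(k,j)$, $k\in\Z/4$, $0\leq j<p_k$, where $(k,0)$ is identified with $(k+2,0)$. Its edges join $(k,j-1)$ to $(k,j)$, and join the two \emph{central} vertices $(1,0)$ and $(2,0)$. It has $n$ vertices. In case (b) it is $T_{p,q,r}$, and in case (c) it is $D_n$, $E_6$, $E_7$ or $E_8$.

Let $\g$ be the Kac--Moody algebra with Dynkin diagram $\Gamma_\pp$. We denote by $\h$ its Cartan subalgebra, by $\alpha_i$ the simple roots, by $e_i,f_i$ the Chevalley generators and by $s_i\in W$ the simple reflections. Consider the word of length $n+2$
\begin{equation}\label{word}
w=w_1w_2w_3w_4,\qquad w_k=s_{(k+1,0)}\,s_{(k,1)}s_{(k,2)}\cdots s_{(k,p_k-1)}.
\end{equation}
We call $w_k$ its $k$th block. Each central vertex occurs twice, and every other vertex once.

Let $\lambda\in\h^*$ and $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. If $\mu=\lambda-\sum d_i\alpha_i$ we call $d_i$ the \emph{depth} of $\mu$ at $i$. A step $\mu\mapsto s_i\mu+m\alpha_i$ changes only the depth at $i$. Its old and new values $d_i,d_i'$ satisfy
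\begin{equation}\label{step}
m=\lambda_i+\sum_{j\sim i}d_j-d_i-d_i',
\end{equation}
the sum being over the neighbours of $i$.

A \emph{closed path} is a sequence of such steps, one for each letter of (\ref{word}), which returns to its starting point. Since (\ref{step}) is symmetric in $d_i$ and $d_i'$, the direction in which the word is read does not matter. Along a closed path the depth at $(k,j)$, $j>0$, is a constant $d_{k,j}$. The depth at a central vertex takes two values, and we write $d_{k,0}$ for the depth at $(k,0)$ during the $k$th block. Put
$$
d_{k,p_k}=0,\qquad \delta_k=d_{k,0}-d_{k,1}.
$$
Let $m_k,m_{k,1},\dots,m_{k,p_k-1}$ be the numbers $m$ for the letters of the $k$th block. Then (\ref{step}) reads
\begin{equation}\label{m}
m_k=\lambda_{k+1,0}+d_{k,0}-\delta_{k-1}-\delta_{k+1},\quad
m_{k,j}=\lambda_{k,j}+d_{k,j-1}-2d_{k,j}+d_{k,j+1}.
\end{equation}
Summation over $0<j<p_k$ gives
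\begin{equation}\label{sum}
\delta_k=d_{k,p_k-1}+\sum_j(m_{k,j}-\lambda_{k,j}),\quad
p_k\delta_k-d_{k,0}=\sum_j(p_k-j)(m_{k,j}-\lambda_{k,j}).
\end{equation}

\begin{lemma}\label{ell}
The Cartan matrix of $\Gamma_\pp$ and the operator $1-w$ on $\h^*$ are invertible.
\end{lemma}

\begin{proof}
If $\lambda$ and all the numbers $m$ vanish, then (\ref{m}) and (\ref{sum}) give $d_{k,j}=(p_k-j)\delta_k$ and $M\delta=0$. So all depths vanish. A null vector of the Cartan matrix is such a solution, with $d_{k,0}=d_{k+2,0}$. Hence the Cartan matrix is invertible and the $\alpha_i$ span $\h^*$. A vector $-\sum d_i\alpha_i$ fixed by $w$ also gives such a solution.
\end{proof}

\begin{lemma}\label{straight}
In the cusp case all powers of the word (\ref{word}) are reduced.
\end{lemma}

\begin{proof}
We first describe the eigenvectors of $w$; this part is valid in all cases. Let $\lambda=0$ and $w^{-1}\mu=\zeta\mu$. Apply to $\mu$ the letters of the periodically repeated word from left to right, and number the blocks by $k\in\Z$. Let $d_{k,j}$ be the depth at $(k,j)$ at the end of the $k$th block, so that $d_{k+4,j}=\zeta d_{k,j}$. Put $y_k=d_{k,0}-d_{k,1}$ and $\kappa=1-\zeta^{-1}$. Equations (\ref{step}) with $m=0$ are
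$$
d_{k,j}+d_{k-4,j}=d_{k,j-1}+d_{k-4,j+1},\qquad
d_{k+1,0}+d_{k-1,0}=d_{k,0}+d_{k-1,1}+d_{k-3,1}.
$$
They are equivalent to
\begin{equation}\label{eig}
d_{k,j}=(\zeta^j+\dots+\zeta^{p_k-1})y_k,\qquad
\kappa d_{k+1,0}=d_{k,0}-y_{k-1}-\zeta^{-1}y_{k+1}.
\end{equation}
Write $[p]=1+\zeta+\dots+\zeta^{p-1}$. We see that eigenvectors correspond to nonzero solutions of
\begin{equation}\label{eig2}
[p_k]\,y_k=y_{k-1}+\zeta^{p_{k+1}-1}y_{k+1},\qquad y_{k+4}=\zeta y_k.
\end{equation}

For real $\zeta\geq1$ this system has the form $y=K(\zeta)y$, where $K(\zeta)$ is an irreducible nonnegative $4\times4$ matrix. In the cusp case $K(1)v<v$ by Lemma \ref{weights}, so $K(1)$ has spectral radius less than $1$. On the other hand, the fourth power of the spectral radius of $K(\zeta)$ is at least $\zeta\prod_k(\zeta^{p_k-1}/[p_k])$, which tends to infinity with $\zeta$. By the Perron--Frobenius theorem (\ref{eig2}) has a positive solution for some $\zeta>1$.

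For the corresponding $\mu$ every reflection strictly increases the depth. This is clear at noncentral vertices. At central vertices the increments are $D_k=d_{k+1,0}-d_{k-1,0}$. Subtracting the second equation (\ref{eig}) for $k-1$ from that for $k+1$ we obtain $D_k=\kappa(D_{k+1}+y_k)$. So $D_{k+1}>0$ implies $D_k>0$. Since $D_k+D_{k+2}=(\zeta-1)d_{k-1,0}>0$ for all $k$, all $D_k$ are positive.

Let $i_1,i_2,\dots$ be the letters of the repeated word and $\beta_l=s_{i_1}\cdots s_{i_{l-1}}\alpha_{i_l}$. The $l$th increment equals $\langle\mu,\beta_l^\vee\rangle$. As all of them are positive, no two roots $\beta_l$ are opposite. Hence the word is reduced.
\end{proof}

Let $G$ be the simply connected Kac--Moody group of $\g$, with maximal torus $T$ and opposite unipotent subgroups $N$, $N^-$. Put
$$
\dot s_i=\exp(-e_i)\exp(f_i)\exp(-e_i),\qquad R_i(u)=\exp(ue_i)\dot s_i .
$$
Thus $R_i(u)$ is the image of $\left(\begin{smallmatrix}u&-1\\1&0\end{smallmatrix}\right)\in SL_2$. For $u=(x_k,a_{k,j})\in\C^{n+2}$ define
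$$
g(u)=g_1g_2g_3g_4,\qquad g_k=R_{(k+1,0)}(x_k)\,R_{(k,1)}(a_{k,1})\cdots R_{(k,p_k-1)}(a_{k,p_k-1}),
$$
and let $\dot w=g(0)$. In the cusp case choose $\tau\in T$ with $\alpha_i(\tau)=b$ for all $i$, where $b>1$ is a large real number. In the finite case put $\tau=1$. The slice and its base point are
\begin{equation}\label{slice}
S=\{g(u)\tau\mid u\in\C^{n+2}\},\qquad g_0=\dot w\tau.
\end{equation}
When (\ref{word}) is reduced, $S=(N\cap\dot wN^-\dot w^{-1})g_0$ and $u$ is a system of coordinates on $S$. In the finite case reducedness will be checked in Lemma \ref{same}; until then $S$ simply means the space of parameters $u$.

Let $V_i$ be the irreducible module whose highest weight is the fundamental weight $\omega_i$. The contravariant Hermitian forms are positive definite on $V_i$ and on the root spaces of $\g$ (\cite{Kac}, Theorem 11.7), and the $\dot s_i$ preserve them.

\begin{proposition}\label{conv}
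Assume the cusp case and let $b$ be sufficiently large. For $u$ in the unit polydisc, $g(u)\tau$ extends to a trace class operator on the Hilbert completion of each $V_i$. Its trace $\chi_i$ is holomorphic in $u$.
\end{proposition}

\begin{proof}
Let $V^D$ be the sum of the weight spaces of $V_i$ of total depth $D$. Then $\dim V^D\leq n^D$. Fix a vertex $j$ and decompose $V_i$ into orthogonal irreducible modules over the $j$th copy of $SL_2$, each spanned by weight vectors. The summands meeting $V^{\leq D}$ have highest weight at most $D+1$ and lie in $V^{\leq2D+1}$. Hence $R_j(u)$, $|u|\leq1$, maps $V^{\leq D}$ to $V^{\leq 2D+1}$ with norm at most $2^{D+1}$. So the norm of $g(u)$ on $V^D$ is at most $C^{D+1}$, where $C$ depends only on $n$. The element $\tau$ acts on $V^D$ by the scalar $\omega_i(\tau)b^{-D}$. For $b>nC$ the trace norms of the restrictions of $g(u)\tau$ to the $V^D$ are therefore uniformly summable.
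\end{proof}

We call $\chi=(\chi_i)$ the conjugation quotient map. In the finite case it is the usual polynomial map $S\to\C^n$.

Let $\bar\g=\bar\n^-\oplus\h\oplus\bar\n$ be the Hilbert completion of $\g$. Put $A=\Ad g_0$ and $\mathcal D=\{X\in\bar\g\mid AX\in\bar\g\}$. In the right trivialization, the tangent space to the conjugacy class of $g_0$ is by definition $(1-A)\mathcal D$. We call $g_0$ \emph{subregular} if this space has codimension $n+2$. The tangent space to $S$ is the sum $\n_w$ of the root spaces of $\beta_1,\dots,\beta_{n+2}$. These are the positive roots $\beta$ with $w^{-1}\beta<0$.

\begin{proposition}\label{transv}
In the cusp case $\bar\g=(1-A)\mathcal D\oplus\n_w$. Thus $g_0$ is subregular, and $S$ is transversal to its conjugacy class.
\end{proposition}

\begin{proof}
By Lemma \ref{ell} we have $(1-A)\h=\h$. The map $A:\g_\alpha\to\g_{w\alpha}$ multiplies norms by $b^{\mathrm{ht}\,\alpha}$.

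Let $P_-$ be the projection onto $\bar\n^-$. The operator $A$ maps $\bar\n^-$ to $\bar\n^-\oplus\n_w$ with norm at most $b^{-1}$. For $Z\in\bar\n^-$ the element $X=\sum_{j\geq0}(P_-A)^jZ$ of $\mathcal D$ satisfies $(1-A)X\equiv Z$ modulo $\n_w$. Let $P_+$ be the projection onto the orthogonal complement of $\n_w$ in $\bar\n$. The operator $A^{-1}P_+$ maps $\bar\n$ to itself with norm at most $b^{-1}$. For $Z\in\bar\n$ the element $X=-\sum_{j\geq1}(A^{-1}P_+)^jZ$ satisfies the same congruence. Hence $\bar\g=(1-A)\mathcal D+\n_w$.

By Lemma \ref{straight} the roots $w^j\beta_l$, $1\leq l\leq n+2$, are distinct, positive for $j\geq0$ and negative for $j<0$. If $X_l\in\g_{\beta_l}$ is a unit vector, it follows that $\|A^jX_l\|\geq b^{|j|}$ for all $j\in\Z$. So there is a bounded linear form equal to $1$ on all $A^jX_l$ and to $0$ on $\h$ and the remaining root spaces. These $n+2$ forms vanish on $(1-A)\mathcal D$ and restrict to a basis of $\n_w^*$. Therefore the sum is direct.
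\end{proof}

\section{The conjugation quotient map on the slice}\label{chars}

In this section we find the first terms of the fundamental characters on $S$ and bring $\chi$ to a normal form. The cusp case and the finite case are treated together.

Write $\beta_1,\dots,\beta_{n+2}$ as above and let $m\in\Z_{\geq0}^{n+2}$. The coefficient of $u^m$ in $g(u)$ maps vectors of weight $\mu$ to vectors of weight $w\mu+\sum m_l\beta_l$. By Lemma \ref{ell} only the weight $\mu=(1-w)^{-1}\sum m_l\beta_l$ contributes to its trace. The same lemma provides $\tau'\in T$ with $\mu(\tau)=((1-w)\mu)(\tau')$ for all weights $\mu$. So the factor $\tau$ multiplies the coefficient of $u^m$ in $\chi_i$ by $\prod\beta_l(\tau')^{m_l}$. After rescaling the coordinates we may omit $\tau$ when calculating Taylor series.

Each monomial of $\chi_i$ thus comes from one closed path through weights of $V_i$, and its exponents are given by (\ref{m}) with $\lambda=\omega_i$. All depths and all exponents are nonnegative integers.

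Using the vector $v$ of Lemma \ref{weights} we assign positive weights to the coordinates and to the characters:
$$
\wt x_k=v_k,\quad \wt a_{k,j}=\wt\chi_{k,j}=(p_k-j)v_k\ \ (j>0),\quad \wt\chi_{k,0}=v_{k-1}+v_{k+1}.
$$
In a series to which a weight $c$ has been assigned, a monomial of weight $c+\eta l$ is said to have \emph{level} $l$. The symbol $O(l)$ stands for a sum of monomials whose levels are integers $\geq l$. We put $a_{k,p_k}=1$.

\begin{proposition}\label{lead}
The fundamental characters on $S$ have the form
\begin{align*}
\chi_{k,0}&=x_{k-1}x_{k+1}-x_ka_{k,1}-x_{k+2}a_{k+2,1}+O(2),\\
\chi_{k,j}&=a_{k,j}-x_ka_{k,j+1}+O(1),\qquad 0<j<p_k.
\end{align*}
The terms $x_ka_{k,1}$ and $x_{k+2}a_{k+2,1}$ of $\chi_{k,0}$ have level $1$. The other displayed terms have level $0$.
\end{proposition}

\begin{proof}
By (\ref{m}) and (\ref{sum}),
$$
m_k+\sum_j(p_k-j)m_{k,j}=\lambda_{k+1,0}+\sum_j(p_k-j)\lambda_{k,j}+(M\delta)_k .
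$$
Multiply by $v_k$ and sum over $k$. Since $M$ is symmetric, we find that the monomial of a closed path has level $\delta_1+\delta_2+\delta_3+\delta_4$.

If $\lambda_{k,j}=0$ for all $j>0$, then (\ref{sum}) shows that $\delta_k\geq0$, and that $\delta_k=0$ forces $d_{k,j}=0$ for all $j\geq0$. If $\lambda=\omega_{k,j}$ with $j>0$, it shows that $\delta_k\geq-1$, and that equality would give $d_{k,0}=-j<0$. So $\delta_k\geq0$ always, and levels are nonnegative integers.

Let $\lambda=\omega_{k,0}$. The only path of level $0$ stays at $\lambda$, and its monomial is $x_{k-1}x_{k+1}$. On a path of level $1$ we have $\delta_l=1$ for one index $l$, and $d_{l',j}=0$ for $l'\neq l$. Then $m_{l+1}=\lambda_{l,0}-1\geq0$, so $l\in\{k,k+2\}$. During block $l+2$ the depth at $(k,0)$ is zero, and the only weight of $V_{k,0}$ with this property is $\lambda$. Hence $d_{l,j}=0$ for $j>0$, and $d_{l,0}=1$. The path moves between $\lambda$ and $\lambda-\alpha_{k,0}$, and its monomial is $x_la_{l,1}$.

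Now let $\lambda=\omega_{k,j}$, $j>0$, and consider a path of level $0$. Then $d_{l,i}=0$ for $l\neq k$, and $d_{k,0}=d_{k,1}$. During block $l+2$, with $l=k$, the path is at a weight $\mu=\lambda-\sum_{i>0}d_{k,i}\alpha_{k,i}$. This is a weight of the module $\bigwedge^j\C^{p_k}$ over the subalgebra $\mathfrak{sl}_{p_k}$ with simple roots $\alpha_{k,i}$, $i>0$. It corresponds to a $j$--element subset $I\subset\{1,\dots,p_k\}$. We have $d_{k,1}=0$ if $1\in I$, and $d_{k,1}=1$ otherwise. Moreover $\langle\mu,\alpha_{k,i}^\vee\rangle=m_{k,i}\geq0$ for $i\geq2$. So $I$ is $\{1,\dots,j\}$ or $\{2,\dots,j+1\}$. In the first case the path stays at $\lambda$, and its monomial is $a_{k,j}$. In the second case it moves between $\mu$ and $\mu-\alpha_{k,0}=s_{(k,0)}\mu$, and its monomial is $x_ka_{k,j+1}$.

All weights on these paths are $W$--conjugate to $\lambda$, and at each step the pairing with the relevant coroot is $0$ or $\pm1$. So each step takes place in a trivial or a two--dimensional $SL_2$--module. From the matrix of $R_i(u)$ we see that a step which keeps the weight contributes $1$ or $u$. The two steps which change the weight together contribute $-1$. This gives the coefficients.
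\end{proof}

Denote the coordinates on the target of $\chi$ by $t=(t_{k,j})$, with $\wt t_{k,j}=\wt\chi_{k,j}$. Let $\mathcal R=\C[[x,t]]$ in the cusp case and $\mathcal R=\C[x,t]$ in the finite case. In the next proposition, isomorphisms are formal at the base points in the cusp case, and polynomial in the finite case.

\begin{proposition}\label{normal}
Up to an automorphism of the target, the map $\chi:S\to\C^n$ is isomorphic to the family over the $t$--space given by the two equations
\begin{equation}\label{nf}
x_{k-1}x_{k+1}=t_{k,0}+\sum_{l\in\{k,k+2\}}\Big(\sum_{0<j<p_l}t_{l,j}x_l^j+x_l^{p_l}U_l(x_l,t)\Big),\qquad k=1,2 .
\end{equation}
In the cusp case the $U_l$ are power series with constant term $1$. In the finite case $U_l=1$.
\end{proposition}

\begin{proof}
There are finitely many monomials of each level. In the cusp case monomials of growing level tend to zero, and in the finite case levels are bounded. So any process which corrects one level at a time converges or terminates. In particular, suppose that a substitution replaces each variable by a series $O(0)$, and that its level $0$ part is invertible. Then it is invertible, and its inverse has the same form.

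By Proposition \ref{lead} we can therefore use the $x_k$ and the $t_{k,j}=\chi_{k,j}$, $j>0$, as coordinates on $S$. Put $t_{k,p_k}=1$ and $F_k=\sum_{j=1}^{p_k}t_{k,j}x_k^j$. Then $a_{k,1}=F_k/x_k+O(1)$. So the graph of $\chi$ is defined in $\mathcal R$ by
$$
E_k=x_{k-1}x_{k+1}-t_{k,0}-F_k-F_{k+2}+H_k,\qquad H_k=O(2),\quad k=1,2 .
$$

Call a monomial of $H_k$ \emph{pure} if it is divisible by none of $x_{k-1}$, $x_{k+1}$ and $x_kx_{k+2}$. Suppose that all monomials of $H_1$ and $H_2$ of level less than $l$ are pure, where $l\geq2$. We remove the other terms of level $l$ by two operations.
\begin{enumerate}
\item[(i)] For a term $yx_kx_{k+2}$ of $H_k$, subtract $yE_{k+1}$ from $E_k$. This replaces the term by $yt_{k+1,0}+O(l+1)$. The degree in $x$ drops, so after finitely many steps no such terms of level $l$ remain.
\item[(ii)] For a term $yx_{k\pm1}$ of $H_k$, substitute $x_{k\mp1}-y$ for $x_{k\mp1}$. This cancels the term, and all other changes in $E_1$ and $E_2$ are $O(l+1)$.
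\end{enumerate}
Neither operation changes the family up to isomorphism over the $t$--space. So we may assume that all monomials of $H_1$ and $H_2$ are pure. The equations become
$$
x_{k-1}x_{k+1}=A_{k,0}(t)+\sum_{l\in\{k,k+2\}}\sum_{j>0}A_{l,j}(t)x_l^j .
$$
Here $A_{k,0}=t_{k,0}+O(2)$. For $j>0$ we have $A_{l,j}=t_{l,j}+O(1)$ relative to the weight $(p_l-j)v_l$, where $t_{l,j}=0$ for $j>p_l$. Hence the $A_{l,j}$ with $j<p_l$ are new coordinates on the target. In the cusp case $A_{l,p_l}-1$ consists of monomials of positive weight. In the finite case the corrections to the $A_{l,j}$ with $j\geq p_l$ have negative weight, so they vanish.
\end{proof}

\section{Semiuniversal deformations of cusp singularities}

In this section we prove the main theorem.

\begin{theorem}\label{main}
Let $X$ be a cusp singularity which is a complete intersection, $X\simeq X_\pp$ with $\pp$ as in (a) or (b). Let $G$ be the simply connected Kac--Moody group with Dynkin diagram $\Gamma_\pp$, $n$ its rank, and let $g_0\in S\subset G$ be given by (\ref{slice}). Then $g_0$ is subregular, and $S$ is transversal to its conjugacy class. The fundamental characters are holomorphic on $S$ near $g_0$ and vanish at $g_0$. The conjugation quotient map
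$$
\chi:(S,g_0)\to(\C^n,0)
$$
is a semiuniversal deformation of $X$.
\end{theorem}

\begin{proof}
Transversality and convergence are Propositions \ref{transv} and \ref{conv}. By Proposition \ref{lead} all monomials of the $\chi_i$ have positive weight, so $\chi(g_0)=0$.

Let $X'$ be the fiber of (\ref{nf}) over $t=0$. Writing $U_k$ for $U_k(x_k,0)$, its equations are
$$
E_k=x_{k-1}x_{k+1}-x_k^{p_k}U_k-x_{k+2}^{p_{k+2}}U_{k+2}.
$$
Define series $h_k$ without constant terms by $(Mh)_k=\log U_k$. The $y_k=x_ke^{h_k}$ are formal coordinates, and
$$
\frac{y_k^{p_k}}{y_{k-1}y_{k+1}}=\frac{x_k^{p_k}U_k}{x_{k-1}x_{k+1}}.
$$
So $e^{h_{k-1}+h_{k+1}}E_k$ is the polynomial (\ref{X}) in the variables $y$. Therefore the germ of $\chi^{-1}(0)$ at $g_0$ is isomorphic to $X$. As it has dimension two, $\chi$ is flat near $g_0$.

We claim that $x_k^j\epsilon_k=0$ in $T^1_{X'}$ for $j\geq p_k$. Put $z_k=x_k^{p_k}U_k\epsilon_k$. In $\mathcal O_{X'}^2$ we have
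$$
x_k\frac{\partial E}{\partial x_k}=z_{k-1}+z_{k+1}-\Big(p_k+\frac{x_kU_k'}{U_k}\Big)z_k .
$$
The matrix of these four relations is congruent to $-M$ modulo the maximal ideal, so it is invertible. Hence the $z_k$ lie in the submodule generated by the derivatives of $E$, which proves the claim.

Next give $\epsilon_k$ the weight $-v_{k-1}-v_{k+1}$, and consider a monomial vector $y\epsilon_k$. If $x_kx_{k+2}$ divides $y$, we can rewrite it in $T^1_{X'}$ using $E_{k+1}$. If $x_{k\pm1}$ divides $y$, we can rewrite it using $\partial E/\partial x_{k\mp1}$. In both cases it is replaced by terms whose weight is greater by at least $1$. Submodules of $\C[[x]]^2$ are closed, so every element of $T^1_{X'}$ is represented by a series in the vectors $x_k^j\epsilon_k$. By the claim, $T^1_{X'}$ is spanned by the $n$ vectors $x_k^j\epsilon_k$, $0\leq j<p_k$. By Lemma \ref{tjur} they form a basis.

Finally, the derivatives of the $U_l$ with respect to $t$ contribute nothing to the Kodaira--Spencer map of (\ref{nf}), again by the claim. So this map sends $\partial/\partial t_{k,j}$ to $-x_k^j\epsilon_k$. It is bijective, and Proposition \ref{KS} completes the proof.
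\end{proof}

\begin{remark}
By \cite{Lo1,SlC} the fundamental characters are coordinates on the partial compactification of $T/W$ at its cusp point. So Theorem \ref{main} identifies the base of the semiuniversal deformation with the germ of that space. Looijenga \cite{Lo2} obtains such an identification from a period map. We neither use his result nor compare the two identifications.
\end{remark}

\section{The algebra $W_s(G)$ for subregular slices of types $D$ and $E$}

In this section we apply Proposition \ref{normal} in the finite case. Thus $G$ is simply connected of type $D_n$ or $E_n$, with Dynkin diagram $T_{p,2,r}$.

The subregular slice of \cite{Se} is attached to an element $s\in W$ of Carter type $D_n(a_1)$ or $E_n(a_1)$. This element has no fixed vectors in $\h$. So the slice has finitely many components, each of the form
$$
\Sigma=(N\cap\dot s^{-1}N^-\dot s)\,\dot s^{-1}
$$
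for a representative $\dot s$ of $s$. We fix one component and write $W_s(G)=\C[\Sigma]$.

Let $\bb=\h\oplus\n$ be the Lie algebra of $TN$. Identify $\g^*$ with $\g$ by the Killing form. Let $\nabla\varphi$ and $\nabla'\varphi=\Ad g^{-1}\nabla\varphi$ be the differentials of a function $\varphi$ at $g\in G$ in the right and the left trivialization.

\begin{proposition}{\bf (\cite{Se}, Sections 1, 3 and 4)}\label{sev}
For the system of positive roots chosen in \cite{Se}, the element $s$ has length $n+2$, and conjugation gives an isomorphism $N\times\Sigma\to N\dot s^{-1}N$. There are operators $r_\pm$ on $\g$, preserving $\bb$ and satisfying $r_+-r_-=\mathrm{id}$, with the following property.

Extend $\varphi,\psi\in W_s(G)$ to $N$--invariant functions on $N\dot s^{-1}N$, and then arbitrarily to a neighbourhood of $g\in\Sigma$ in $G$. Then $Z=\nabla\varphi-\nabla'\varphi$ lies in $\bb$, the vector $\xi_\varphi=r_+Z-\Ad g\,(r_-Z)$ is tangent to $N\dot s^{-1}N$, and the Poisson bracket of $W_s(G)$ is
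$$
\{\varphi,\psi\}(g)=2\langle\xi_\varphi,\nabla\psi\rangle .
$$
In particular, the restrictions of class functions are central.
\end{proposition}

\begin{lemma}\label{same}
The word (\ref{word}) is reduced, and there is an isomorphism of varieties $\Sigma\simeq S$ commuting with $\chi$.
\end{lemma}

\begin{proof}
Every eigenvalue $\zeta$ of $w^{-1}$ is a zero of the determinant of the system (\ref{eig2}). For $\pp=(p,1,r,1)$ this determinant is
$$
[p][r]-(1+\zeta^{p-1})[r]-(1+\zeta^{r-1})[p]+\zeta^{p+r-2}+1-\zeta^{p+r-1}-\zeta^{-1}.
$$
In types $D_n$, $E_6$, $E_7$, $E_8$ its product with $-\zeta$ equals, respectively,
$$
(\zeta^{n-2}+1)(\zeta^2+1),\qquad \zeta^6+\zeta^3+1,\qquad \zeta^7+1,\qquad \zeta^8-\zeta^4+1 .
$$
No zero of these polynomials has order equal to the Coxeter number. So $w$ is not conjugate to a Coxeter element.

By Lemma \ref{ell} the class of $w$ is elliptic, so each of its elements involves all simple reflections. By parity, the minimal length in this class is $n+2$, and (\ref{word}) is reduced. The only elliptic class of minimal length $n+2$ is $D_n(a_1)$ or $E_n(a_1)$ (\cite{GP}, Section 3.4 and Appendix B). Thus $w$ and $s^{-1}$ are elements of minimal length in the same elliptic class. By \cite{GP}, Theorem 3.2.7, they are related by a sequence of cyclic shifts of reduced words.

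For a reduced word of $w'\in W$ the products $R_{i_1}(u_1)\cdots R_{i_l}(u_l)$ parametrize the variety $(N\cap\dot w'N^-\dot w'^{-1})\dot w'$, which does not depend on the word. Moving the first factor to the end gives an isomorphism onto the variety of the shifted word, and it preserves conjugacy classes. Finally, all representatives of $s^{-1}$ are $T$--conjugate because $1-s$ is invertible.
\end{proof}

\begin{theorem}\label{poisson}
Let $G$ be simply connected of type $D_n$ or $E_n$ with Dynkin diagram $T_{p,2,r}$, and let $s\in W$ be of type $D_n(a_1)$ or $E_n(a_1)$. Let $P,Q,R$ be the generic monic polynomials of degrees $p,2,r$ without constant terms. Denote their $n-1$ coefficients by $t_1,\dots,t_{n-1}$ and put
$$
F=xyz-P(x)-Q(y)-R(z).
$$
Then there is an isomorphism $W_s(G)\simeq\C[x,y,z,t_1,\dots,t_{n-1}]$ which takes the algebra of class functions onto $\C[t_1,\dots,t_{n-1},F]$. The $t_i$ are central, and for a constant $c\neq0$
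$$
\{x,y\}=c\,\frac{\partial F}{\partial z},\qquad \{y,z\}=c\,\frac{\partial F}{\partial x},\qquad \{z,x\}=c\,\frac{\partial F}{\partial y}.
$$
\end{theorem}

\begin{proof}
By Lemma \ref{same} and Proposition \ref{normal}, the map $\chi:\Sigma\to\C^n$ is isomorphic to the family
$$
x_1x_3=t_{2,0}+x_2+x_4,\qquad x_2x_4=t_{1,0}+P(x_1)+R(x_3).
$$
Eliminate $x_4$ and put $(x,y,z)=(x_1,x_2,x_3)$ and $Q(y)=y^2+t_{2,0}y$. The remaining equation is $t_{1,0}=F$. This gives the isomorphism of algebras.

The critical set of $\chi|_\Sigma$ is given by the vanishing of the derivatives of $F$ in $x,y,z$. These equations determine the linear coefficients of $P,Q,R$, so this set has codimension three. Outside it the Poisson tensor is tangent to the two--dimensional fibers of $\chi$. Hence the bracket has the stated form with a regular function $c$, which extends to a polynomial on $\Sigma$. It suffices to show that $c$ has no zeros outside the critical set, for then it is a nonzero constant.

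Let $g\in\Sigma$ be a noncritical point. The differentials of the $\chi_i$ are independent at $g$, so $g$ is regular (\cite{St}, Theorem 8.1). Hence the $\nabla'\chi_i$ span the fixed space of $\Ad g$ in $\g$.

Suppose that $d\varphi(g)$ lies in the kernel of the Poisson tensor. Then $\xi_\varphi$ is tangent to the $N$--orbit of $g$, that is, $\xi_\varphi=X-\Ad g\,X$ for some $X\in\n$. Put $Y=r_-Z-X\in\bb$. Then
$$
\Ad g\,Y=r_+Z-X\in\bb,\qquad (\Ad g-1)Y=Z=(\Ad g-1)\nabla'\varphi .
$$
The first relation and $Y\in\bb$ show that $Y$ is orthogonal to $\n+\Ad g^{-1}\n$, which is the tangent space to $N\dot s^{-1}N$ in the left trivialization. The second shows that $\nabla'\varphi-Y$ is a linear combination of the $\nabla'\chi_i$. So on $\Sigma$ the differential $d\varphi(g)$ is a linear combination of the $d\chi_i(g)$. The kernel of the Poisson tensor at $g$ therefore has dimension at most $n$, and $c(g)\neq0$.
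\end{proof}

\begin{remark}
The surfaces $F=\mathrm{const}$ are not new. In types $D_4$, $E_6$, $E_7$ and $E_8$, affine del Pezzo surfaces of this shape appear in the theory of generalized double affine Hecke algebras of rank one \cite{EOR}, and Jacobian brackets of this kind are quantized in \cite{EG}. Theorem \ref{poisson} identifies them with the fibers of the conjugation quotient map on the subregular slices.
\end{remark}

\end{document}
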